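\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\Rf}{\mathsf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}

\title[Willmore flows of tori of revolution]{Willmore flows of tori of revolution:\\ unconditional convergence in a fixed conformal class\\ and singularities in finite and infinite time}
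\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the conformally constrained Willmore flow of every torus of revolution exists for all time and converges smoothly, with no rescaling or reparametrization. This removes the singular alternative from a theorem of Dall'Acqua, M\"uller, Rupp and Schlierf. We then show that the classical Willmore flow of closed surfaces develops singularities in finite time. This happens for every figure-eight torus of energy at most $12\pi$ in the symmetry class studied by those authors. We also construct tori whose Willmore flow exists for all time and collapses to a doubly covered sphere. Both kinds of singularity occur at energies arbitrarily close to $8\pi$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon\Sigma\to\R^3$ be an immersion of a closed surface, with unit normal $N$, area measure $\mu$ and mean curvature $H$ (the average of the principal curvatures). Its \emph{Willmore energy}
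\[
\W(f)=\int_\Sigma H^2\dd\mu
\]
is M\"obius invariant, and it is at least $8\pi$ if $f$ has a double point \cite{LY}. The associated $L^2$-gradient flow is the \emph{Willmore flow}
\begin{equation}\label{eq:WF}
\partial_tf=-\nabla\W(f)=-(\Delta H+|A^0|^2H)N,
\end{equation}
where $A^0$ is the trace-free second fundamental form. For initial energy at most $8\pi$, this flow converges for spheres \cite{KS} and for tori of revolution \cite{DMSS}. In both cases there are singular solutions just above that level \cite{Blatt,DMSS}.

\subsection{The Willmore flow with fixed conformal class}
Dall'Acqua, M\"uller, Rupp and Schlierf \cite{DMRS} introduced the \emph{conformally constrained Willmore flow} of tori. Its velocity is the $L^2(\mathrm d\mu)$-projection of $-\nabla\W(f)$ onto the variations that preserve the conformal class, and its stationary points are the conformally constrained Willmore tori.

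For tori of revolution they prove the following alternative \cite[Theorem 1.1]{DMRS}: the total hyperbolic curvature of the profile curve tends to zero along a sequence of times, or the flow is global and converges after reparametrization. They deduce convergence if $\W(f_0)\le8\pi$, or if the profile curve has turning number $m$ and hyperbolic length less than $2\pi|m|$. We show that no condition is needed.

\begin{theorem}\label{thm:A}
Let $f_0$ be any smooth immersed torus of revolution. The conformally constrained Willmore flow starting at $f_0$ exists for all $t\ge0$ and converges smoothly to a conformally constrained Willmore torus $f_\infty$ in the conformal class of $f_0$. More precisely, there is $\beta>0$ such that
\[
\|f(t)-f_\infty\|_{C^k}\le C_k(1+t)^{-\beta}\qquad\text{for all }k\in\mathbb N,\ t\ge0.
\]
\end{theorem}

The total curvature enters \cite{DMRS} because the Lagrange multiplier is estimated by testing the equation with the unit normal. We test with the vertical translation of the half-plane instead. The multiplier then has a coefficient that is always positive (Lemma \ref{lem:lambda}). This replaces the scaling argument of Dziuk, Kuwert and Sch\"atzle for Euclidean curves \cite{DKS}.

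\subsection{Analysis of singularities}
For \eqref{eq:WF}, Mayer and Simonett \cite{MaSi} gave numerical evidence of singularities in finite time. The arguments of \cite{Blatt,DMSS} do not decide whether the singular time is finite, and the question is recorded as open in \cite{DMRS}. For the Dirichlet problem, Blatt and Schlierf \cite{BS} recently found global solutions with bounded curvature and unbounded diameter. We know of no earlier example of a closed surface in $\R^3$ for which the question has been decided. We show that both cases occur. Write $\Rf(x,y)=(-x,y)$, where the $x$-axis is the axis of revolution.

\begin{theorem}\label{thm:B}
Let $f_0$ be a torus of revolution with $\W(f_0)\le12\pi$ whose profile curve $\gamma_0$ has turning number zero. Let $T$ be the maximal existence time of its Willmore flow.
\begin{enumerate}[(i)]
\item If $T=\infty$, then there are $t_j\to\infty$ such that, after translation and rescaling, the area measures of $f(t_j)$ converge weakly to twice that of the unit sphere.
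\item If $\gamma_0(-u)=\Rf\gamma_0(u)$ for all $u\in\S^1$, then $T<\infty$.
\item We also have $T<\infty$ on a $C^2$-open set of profile curves that contains curves with $\W(f_0)$ arbitrarily close to $8\pi$.
\end{enumerate}
In (ii) and (iii) the area stays between two positive constants, and the distance from the surface to the axis tends to zero along a sequence $t_j\nearrow T$.
\end{theorem}

The class in (ii) contains all initial data of \cite[Proposition 5.4]{DMRS}. That proposition identifies an inverted catenoid as the limit under the hypothesis that $T=\infty$ and the area does not degenerate, which was suggested by the computations in \cite{BGN}. By (ii), this hypothesis is never satisfied. On the other hand, the behavior in (i) does occur, so the symmetry assumption in (ii) cannot be dropped.

\begin{theorem}\label{thm:C}
There are tori of revolution with turning number zero and energy arbitrarily close to $8\pi$ whose Willmore flow exists for all time and has unbounded curvature. As $t\to\infty$, their area measures converge weakly to twice that of a round sphere.
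\end{theorem}

The main step towards Theorem \ref{thm:B} is that, below $12\pi$, almost critical tori cannot converge to an inverted catenoid. The inverted catenoid carries a nonzero flux, and a small catenoidal neck cannot transmit it. This flux is the first residue of the theory of Willmore bubbling \cite{LR}; see \cite{Marque} for other obstructions to gluing Willmore bubbles. The use of such an obstruction as a lower bound for the gradient follows Topping's idea of repulsion for harmonic maps \cite{Topping}. Related descriptions of degenerating curves and tori are given in \cite{Schlierf,SSW}.

All our results use rotational symmetry. We do not treat Blatt's spheres, and we do not claim that $12\pi$ is optimal.

\subsection{Structure of this article}
Section \ref{sec:prelim} reduces both flows to profile curves. Section \ref{sec:est} contains the curvature estimates, and Section \ref{sec:conv} proves Theorem \ref{thm:A}. Theorems \ref{thm:B} and \ref{thm:C} are proved in Sections \ref{sec:finite} and \ref{sec:infinite}, which are independent of Sections \ref{sec:est} and \ref{sec:conv}. The initial data are constructed in Appendix \ref{app}.

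\section{Geometric preliminaries}\label{sec:prelim}

\subsection{Tori of revolution and hyperbolic geometry}
Let $\H^2=\R\times(0,\infty)$ carry the metric $g=y^{-2}(\mathrm dx^2+\mathrm dy^2)$. A \emph{closed curve} is an immersion $\gamma=(x,y)$ of $\S^1=\R/2\pi\Z$ into $\H^2$, smooth unless stated otherwise. Rotating it about the $x$-axis gives a torus $f_\gamma$.

We write $u$ for the parameter, $s$ for hyperbolic arc length, $'=\partial_s$, and $L$ for the hyperbolic length. Integrals and norms are taken over one period with respect to $\mathrm ds$ unless indicated. The tangent angle $\theta$ and the hyperbolic curvature $\kappa$ satisfy
\begin{equation}\label{eq:frenet}
x'=y\cos\theta,\qquad y'=y\sin\theta,\qquad \theta'=\kappa-\cos\theta.
\end{equation}
The unit normal is $n=y(-\sin\theta,\cos\theta)$, and the turning number is $\frac1{2\pi}\int\theta'$. Put
\[
\E=\int\kappa^2,\qquad \A=\int y^2,\qquad G=2\kappa''+\kappa^3-2\kappa .
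\]
Then $\W(f_\gamma)=\frac\pi2\E$, and $f_\gamma$ has area $2\pi\A$.

\begin{lemma}\label{lem:basic}
For a closed curve and an interval $J$ of length at most $L$,
\[
\int\cos^2\theta\le\E,\quad \int|\kappa\cos\theta|\le\E,\quad L\ge\frac{\pi^2}{\E},\quad \int_Jy\le(2+3\E)\max_Jy .
\]
Moreover $\max y\le e^{L/2}\min y$. If $\E\le M$, then $\A$ is comparable to $\max y^2$, with constants depending only on $M$.
\end{lemma}
\begin{proof}
Integrating $(\sin\theta)'=\kappa\cos\theta-\cos^2\theta$ and using Cauchy--Schwarz gives the first two bounds. Hence $2\pi\le\int|\theta'|\le2\sqrt{\E L}$. The fourth bound follows from $y=(y\sin\theta)'+y(2\cos^2\theta-\kappa\cos\theta)$. The remaining claims follow from these bounds and $|(\log y)'|\le1$.
\end{proof}

Note that $\int_Jy$ is the Euclidean length of $\gamma|_J$.

\subsection{Evolution equations and the two flows}
If $\partial_t\gamma=Vn$, then
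\begin{equation}\label{eq:evol}
\partial_t\,\mathrm ds=-\kappa V\mathrm ds,\qquad \partial_t\kappa=V''+(\kappa^2-1)V,\qquad \partial_t\E=\int GV .
\end{equation}
Both flows have the form
\begin{equation}\label{eq:flow}
\partial_t\gamma=-\frac{U}{4y^4}\,n,\qquad U=G-\lambda\kappa .
\end{equation}
For the Willmore flow $\lambda=0$. For the constrained flow
\begin{equation}\label{eq:lambda}
\lambda=\lambda(\gamma)=\int y^{-4}\kappa G\Big/\int y^{-4}\kappa^2,
\end{equation}
so that $L$ is constant. In both cases $\partial_t\E=-\frac14\int y^{-4}U^2$. We use the following known facts.
\begin{enumerate}[(F1)]
\item For either choice of $\lambda$, every closed curve has a unique maximal smooth evolution by \eqref{eq:flow}, and $f_\gamma$ then solves the corresponding flow of surfaces. The conformal class of $f_\gamma$ is determined by $L$. With \eqref{eq:lambda}, $f_\gamma$ is a conformally constrained Willmore torus if and only if $U=0$. See \cite[Section 2]{DMRS}.
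\item A maximal Willmore flow of closed curves along which $L$ is bounded exists for all time \cite[Theorem C.1]{DMRS}; see also \cite{DMSS}.
\item No closed curve with $G=0$ has turning number zero \cite[Corollary 5.8]{MuSp}. This rests on the classification of elasticae in \cite{LS}.
\item A closed curve with turning number zero has a double point, so $\E\ge16$ by \cite{LY}.
\end{enumerate}

\subsection{Mean curvature and flux}
Define
\[
h=\frac{\kappa-2\cos\theta}{y},\qquad F=h'\sin\theta-\tfrac12\kappa h\cos\theta .
\]
Up to orientation, $h$ is twice the mean curvature of $f_\gamma$. The function $F$ is the flux associated with translations along the axis.

\begin{lemma}
Along every curve,
\begin{gather}
\kappa^2=y^2h^2+4(\sin\theta)',\qquad (y\cos\theta)'=-hyy',\qquad (y\kappa)'=y^2h',\label{eq:id1}\\
h''+\tfrac12\kappa^2h=\frac{G}{2y},\qquad F'=\frac{G\sin\theta}{2y}.\label{eq:id2}
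\end{gather}
\end{lemma}
\begin{proof}
By \eqref{eq:frenet}, $yh'=\kappa'+\kappa\sin\theta$ and $yh''=\kappa''+\kappa^2\cos\theta-\kappa$. Together with \eqref{eq:frenet}, this gives the first four identities. Finally,
\[
F'=(h''+\tfrac12\kappa^2h)\sin\theta+\tfrac12\cos\theta\,\big[h'(\kappa-2\cos\theta)-h(\kappa'+\kappa\sin\theta)\big],
\]
and the bracket vanishes.
\end{proof}

Where $|\sin\theta|\ge\frac12$, we read the definition of $F$ as a linear equation for $h$:
\begin{equation}\label{eq:first}
h'=\frac{F}{\sin\theta}+\omega h,\qquad \omega=\frac{\kappa\cos\theta}{2\sin\theta},\qquad |\omega|\le|\kappa\cos\theta| .
\end{equation}
By Lemma \ref{lem:basic}, the integral of $|\omega|$ over such an arc is at most $\E$, however long the arc is.

\section{Curvature estimates}\label{sec:est}

In this section and the next, $\gamma$ is a maximal constrained flow on $[0,T)$. In this section, constants depend only on $\gamma(0)$ and on the number of derivatives.

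\subsection{Controlling the Lagrange multiplier}
\begin{lemma}\label{lem:lambda}
For every closed curve, every $\lambda\in\R$ and $U=G-\lambda\kappa$,
\[
(\lambda+2)\int\frac1y=\int\frac{\kappa^2}{y}-\int\frac{U\cos\theta}{y}.
\]
In particular, $|\lambda+2|\le e^{L/2}\big(\E/L+\|U\|_2/\sqrt L\big)$.
\end{lemma}
\begin{proof}
Let $v=1/y$ and $\varphi=\cos\theta/y$. By \eqref{eq:frenet}, $\varphi'=\kappa v'$ and $v''=v-\kappa\varphi$. Hence $\int\kappa\varphi=\int v$, and
\[
\int2\kappa''\varphi=-\int(\kappa^2)'v'=\int\kappa^2v-\int\kappa^3\varphi .
\]
Therefore $\int U\varphi=\int\kappa^2v-(2+\lambda)\int v$. The estimate follows from $\max y\le e^{L/2}\min y$.
\end{proof}

\subsection{Energy estimates}
The flow might a priori shrink or expand. We absorb this into a change of time, which takes the place of the iterated rescaling in \cite{DMRS}. Let $\rho(t)$ be the value of $y$ at the parameter $u=0$, and define $\tau\in[0,\tau_*)$ by $\mathrm d\tau=\rho^{-4}\mathrm dt$. Then
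\[
\partial_\tau\gamma=Vn,\qquad V=-aU,\qquad a=\frac{\rho^4}{4y^4}\in\big[\tfrac14e^{-2L},\tfrac14e^{2L}\big].
\]
Consequently
\begin{equation}\label{eq:diss}
\partial_\tau\E\le-c\|U\|_2^2,\qquad \int_0^{\tau_*}\|U\|_2^2\dd\tau\le C .
\end{equation}

\begin{proposition}\label{prop:est}
All arc length derivatives of $\kappa$ and of $V$ are bounded uniformly on $[0,\tau_*)$.
\end{proposition}
\begin{proof}
We adapt the interpolation method of \cite{DKS,DMRS}. Fix $m\ge1$, and put $I=\|\kappa^{(m)}\|_2^2$ and $N=1+\|\kappa^{(m+2)}\|_2$.

Let $P_k$ denote any finite sum of terms $b(a,\theta)\prod_i\kappa^{(j_i)}$, where $b$ is smooth and $2\pi$-periodic in $\theta$, all $j_i\le m+2$, and $\sum_i(j_i+\frac12)\le k$. Since $a'=-4a\sin\theta$ and $\theta'=\kappa-\cos\theta$, differentiation raises $k$ by at most one, and $a^{(i)}=P_{i-1}$ for $i\ge1$.

Since $L$ is fixed and $\E$ is bounded, the Gagliardo--Nirenberg inequalities give
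\[
\|\kappa^{(j)}\|_2\le CN^{\frac{j}{m+2}}\quad(j\le m+2),\qquad \|\kappa^{(j)}\|_\infty\le CN^{\frac{j+1/2}{m+2}}\quad(j\le m+1).
\]
For $\frac12\le k\le m+\frac72$, each term of $P_k$ has at most one factor of order $m+2$. Estimating a factor of highest order in $L^2$ and the others in $L^\infty$, we get
\begin{equation}\label{eq:P}
\|P_k\|_2\le CN^{\frac{k-1/2}{m+2}} .
\end{equation}

By \eqref{eq:evol} and $[\partial_\tau,\partial_s]=\kappa V\partial_s$, we have $\frac12\partial_\tau I=\int\kappa^{(m)}\big(V^{(m+2)}+Z[V]\big)$, where
\[
Z[V]=\big((\kappa^2-1)V\big)^{(m)}+\sum_{i=0}^{m-1}\big(\kappa V\kappa^{(m-i)}\big)^{(i)}-\tfrac12\kappa V\kappa^{(m)} .
\]
Split $V=V_0+\lambda V_1$ with $V_0=-aG$ and $V_1=a\kappa$. Then
\[
V_0^{(m)}=-2a\kappa^{(m+2)}+P_{m+3/2},\qquad Z[V_0]=P_{m+7/2},\qquad V_1^{(m+2)}+Z[V_1]=P_{m+5/2}.
\]
Integrating by parts twice in $\int\kappa^{(m)}V_0^{(m+2)}$ and using \eqref{eq:P}, we obtain
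\[
\partial_\tau I+cN^2\le CN^{\frac{2m+3}{m+2}}+C|\lambda|\sqrt I\,N .
\]
Now $\lambda^2\le C+C\|U\|_2^2$ by Lemma \ref{lem:lambda}, and $I\le CN^{2m/(m+2)}$. Young's inequality therefore gives
\[
\partial_\tau I+I\le C+C\|U\|_2^2\,I .
\]
By \eqref{eq:diss} and Gronwall's lemma, $I$ is bounded. As $m$ was arbitrary, all derivatives of $\kappa$ are bounded. Then $\lambda$ is bounded by \eqref{eq:lambda}, and so are all derivatives of $V$.
\end{proof}

\section{Proof of convergence}\label{sec:conv}

\subsection{A gradient inequality}
We use the {\L}ojasiewicz--Simon inequality in the following form; see \cite[Corollary 3.11]{Chill} and \cite{Rupp}. Let $X\subset Y$ be a dense continuous embedding of Hilbert spaces. Let $\Phi$ be analytic near $0\in X$, with analytic $Y$-gradient $\nabla\Phi\colon X\to Y$. Suppose that $\nabla\Phi(0)=0$ and that the derivative of $\nabla\Phi$ at $0$ is Fredholm of index zero. Then, for some $\vartheta\in(0,\frac12]$,
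\[
|\Phi(v)-\Phi(0)|^{1-\vartheta}\le C\|\nabla\Phi(v)\|_Y\qquad\text{near }0 .
\]
A version of the next lemma is stated in \cite{DMRS}. We include a short proof.

\begin{lemma}\label{lem:LS}
Let $\hat\gamma$ be a closed curve. There are $C>0$ and $\vartheta\in(0,\frac12]$ such that
\[
|\E(\gamma)-\E(\hat\gamma)|^{1-\vartheta}\le C\|G-\lambda(\gamma)\kappa\|_2
\]
for all closed curves $\gamma$ of the same length in a $C^\infty$-neighborhood of $\hat\gamma$.
\end{lemma}
\begin{proof}
If the right-hand side does not vanish at $\hat\gamma$, the claim follows by continuity. Otherwise put $\gamma_w=\hat\gamma+w\hat n$ and $\hat\lambda=\lambda(\hat\gamma)$. On $X=H^4(\S^1)\times\R\subset Y=L^2(\S^1)\times\R$ consider
\[
\Phi(w,\nu)=\E(\gamma_w)+(\hat\lambda+\nu)\big(L(\gamma_w)-L(\hat\gamma)\big).
\]
Its gradient is $\big(J_w\,(G-(\hat\lambda+\nu)\kappa),\,L(\gamma_w)-L(\hat\gamma)\big)$, where $J_w=\langle\hat n,n\rangle_g\,\mathrm ds/\mathrm d\hat s$ is close to $1$. Both $\Phi$ and $\nabla\Phi$ are analytic near $0$, and $\nabla\Phi(0)=0$. The derivative of $\nabla\Phi$ at $0$ is a compact perturbation of $(w,\nu)\mapsto(2w''''+w,\nu)$, so it is Fredholm of index zero. Every curve near $\hat\gamma$ is a reparametrization of some $\gamma_w$ with $w$ small. Now take $\nu=\lambda(\gamma)-\hat\lambda$.
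\end{proof}

\subsection{Global existence and convergence}
\begin{proof}[Proof of Theorem \ref{thm:A}]
Write $|V|_k=\sum_{j\le k}\|V^{(j)}\|_\infty$. We first claim that if
\begin{equation}\label{eq:crit}
\int_0^{\tau_*}|V|_k\dd\tau<\infty\quad\text{for all }k,
\end{equation}
then $\gamma$ converges smoothly to an immersion into $\H^2$ as $\tau\to\tau_*$. Indeed, with $v=|\partial_u\gamma|_g$ we have $\partial_\tau\log y=V\cos\theta$ and $\partial_\tau\log v=-\kappa V$. So $y$ and $v$ stay between positive constants. Since $\partial_u=v\partial_s$, Proposition \ref{prop:est} and induction on $k$ give $|\partial_\tau\partial_u^k\log v|\le C_k|V|_k$. Hence $\|\partial_\tau\gamma\|_{C^k(\S^1)}\le C_k|V|_k$, which proves the claim.

If $\tau_*<\infty$, then \eqref{eq:crit} holds by Proposition \ref{prop:est}. Then $\rho$ is bounded, so $T<\infty$, and the flow can be restarted at time $T$ by (F1). This contradicts maximality. Hence $\tau_*=\infty$.

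Parametrize $\gamma(\tau)$ by arc length, and move its initial point to $(0,1)$ by a horizontal translation and a dilation. These operations do not change $\E$, $\lambda$ or $\|U\|_2$. By Proposition \ref{prop:est}, the normalized curves are precompact in $C^\infty$. Their limit points as $\tau\to\infty$ form a compact set, on which $\E$ equals $\E_\infty=\lim_{\tau\to\infty}\E(\gamma(\tau))$. Cover this set by finitely many neighborhoods from Lemma \ref{lem:LS}. We find $\vartheta\in(0,\frac12)$ with
\[
(\E-\E_\infty)^{1-\vartheta}\le C\|U\|_2\quad\text{for all large }\tau .
\]
With \eqref{eq:diss} this gives $\E-\E_\infty\le C\tau^{-1-\alpha}$, where $\alpha=2\vartheta/(1-2\vartheta)$. It follows that $\int_\tau^{2\tau}\|V\|_2^2\le C\tau^{-1-\alpha}$.

By Proposition \ref{prop:est} and interpolation, $|V|_k\le C_{k,\sigma}\|V\|_2^{1-\sigma}$ for every $\sigma\in(0,1)$. For small $\sigma$, H\"older's inequality yields
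\[
\int_\tau^{2\tau}|V|_k\le C_k\,\tau^{\frac{1+\sigma}2-(1+\alpha)\frac{1-\sigma}2}\le C_k\,\tau^{-\alpha/4}.
\]
Summing over dyadic intervals proves \eqref{eq:crit} and convergence at the rate $\tau^{-\alpha/4}$. In particular $\rho$ has a positive limit, so $t$ is comparable to $\tau$ and $T=\infty$. The limit curve has length $L$ and satisfies $U=0$ by \eqref{eq:diss}. The theorem follows from (F1).
\end{proof}

\section{Singularities of the Willmore flow: finite time}\label{sec:finite}

From now on $\lambda=0$ and $\E\le24$. Define
\[
D=\Big(\int y^{-4}G^2\Big)^{1/2},\qquad \D=\A D .
\]
The quantity $\D$ is scale invariant. If $\max y=1$, then by Lemma \ref{lem:basic} it is comparable to $D$, and
\begin{equation}\label{eq:small}
\|G\|_2\le D,\qquad \int\frac{|G|}{y}\le\sqrt\A\,D\le CD .
\end{equation}

\subsection{Almost critical curves}
A solution $\kappa\in L^2(\R)$ of $G=0$ is either zero or a translate of $\pm2\sech s$. In the first case the curve is a vertical line or a semicircle. In the second case we call it a \emph{loop}. A loop has energy $8$ and is the image of $(s,\cosh s)$ under an isometry of $\H^2$. Up to horizontal translation, dilation, reflection and a shift of $s$, it is therefore one of the following.
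\begin{itemize}
\item The \emph{catenary} $(s,\cosh s)$. Here $\sin\theta=\tanh s$ and $\kappa=2\cos\theta=2\sech s$.
\item An \emph{inverted catenary} $-1/(s-q+i\cosh s)$ with $q\in\R$, in complex notation. As $s\to\pm\infty$ we have $y\sim2e^{-|s|}$, $\kappa\sim4e^{-|s|}$ and $\sin\theta\to\mp1$. Hence $h'\to\mp4$, and the constant $F$ equals $4$.
\end{itemize}
A reflection or a reversal of orientation changes the signs of both $h$ and $F$. So on every inverted catenary
\begin{equation}\label{eq:invcat}
F\neq0,\qquad h/F\to-\infty\quad\text{as }s\to\pm\infty .
\end{equation}

Given curves $\gamma_j$ and points $s_j$, a \emph{model at $s_j$} is a subsequential $C^3_{\rm loc}(\R)$-limit of the curves $\big(\gamma_j(s_j+\cdot)-(x_j(s_j),0)\big)/y_j(s_j)$.

\begin{proposition}\label{prop:PS}
Let $\gamma_j$ be closed curves with turning number zero such that $\sup_j\E(\gamma_j)<24$, $\max y_j=1$, $\gamma_j(0)=(0,1)$ and $D(\gamma_j)\to0$. Then $\kappa_j$ is uniformly bounded, and the following holds along a subsequence.
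\begin{enumerate}[(a)]
\item We have $L_j\to\infty$, and $y_j$ has exactly two local maxima and two local minima per period. Outside a fixed hyperbolic distance from these four points, $|\sin\theta_j|\ge\frac12$.
\item Near the two maxima, $\gamma_j$ converges in $C^3_{\rm loc}$ to the unit semicircle, traversed in opposite directions. The part of $\gamma_j$ at distance at least $r$ from the maxima has Euclidean length tending to zero as $j\to\infty$ and then $r\to\infty$.
\item The minima tend to $(\pm1,0)$, and the models there are catenaries.
\end{enumerate}
\end{proposition}
\begin{proof}
We pass to subsequences freely and mostly omit the index $j$.

\emph{Step 1: models.} Testing the definition of $G$ with $\kappa$ gives $2\|\kappa'\|_2^2\le\E\|\kappa\|_\infty^2+\sqrt\E D$. Also $\|\kappa\|_\infty^2\le\E/L+2\sqrt\E\|\kappa'\|_2$. Hence $\kappa$ is bounded in $L^\infty$ and in $H^2$. So models exist at any sequence of points, and they satisfy $G=0$.

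If $L_j$ were bounded, the limit would be a closed curve contradicting (F3). Thus $L_j\to\infty$, and each model has finite energy. Since $\sup_j\E(\gamma_j)<24$, there cannot be loops as models at three sequences of points whose mutual distances diverge.

\emph{Step 2: descending from a cap.} Call semicircles and inverted catenaries \emph{caps}. The model at $0$ has $y\le1$, so it is a cap. Fix $s_0$ so large that this model has $\sin\theta<-\frac34$ on $[s_0,\infty)$ and $\sin\theta>\frac34$ on $(-\infty,-s_0]$. Let $a_j$ be the first point after $s_0$ where $\sin\theta=-\frac12$. Let $b_j$ be the last point before $L_j-s_0$ where $\sin\theta=\frac12$. They exist because $y$ is periodic, and
\[
a_j<b_j,\qquad a_j\to\infty,\qquad L_j-b_j\to\infty .
\]
The model at $a_j$ has $\sin\theta\le-\frac12$ on $(-\infty,0]$, with equality at $0$. It is therefore neither a cap nor a vertical line, so it is a catenary. The same holds at $b_j$.

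\emph{Step 3: the model at $0$ is not an inverted catenary.} Suppose that it is. By Step 1, $b_j-a_j$ is bounded. So $[a_j,b_j]$ corresponds in the limit to the interval $\{|\tanh s|\le\frac12\}$ of a single catenary.

By \eqref{eq:id2} and \eqref{eq:small}, $F$ converges uniformly on the whole curve to the flux $F_\infty\ne0$ of the model at $0$. After a reflection we may assume $F_\infty>0$. By \eqref{eq:invcat}, we may take $s_0$ so large that $h(s_0)<0$ and $h(L_j-s_0)<0$. Solve \eqref{eq:first} forward on $[s_0,a_j]$ and backward on $[b_j,L_j-s_0]$. For large $j$ this gives
\[
h(a_j)\le-\tfrac12e^{-24}F_\infty\,(a_j-s_0),\qquad h(b_j)\le-\tfrac12e^{-24}F_\infty\,(L_j-s_0-b_j).
\]
Thus $h(a_j)$ and $h(b_j)$ both tend to $-\infty$.

Let $m_j=\max_{[a_j,b_j]}(|h|+|h'|)$, so that $m_j\to\infty$. By \eqref{eq:id2} and \eqref{eq:small}, $h/m_j$ converges in $C^1$ on this interval to a function $\hat h\not\equiv0$, which is nonpositive at both ends. Since $F/m_j\to0$, the definition of $F$ gives
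\[
\hat h'\tanh s-\hat h\sech^2s=0 .
\]
Hence $\hat h$ is a nonzero multiple of $\tanh s$. This has opposite signs at the two ends, a contradiction.

\emph{Step 4: the double sphere.} The model at $0$ is thus the unit semicircle, say traversed from left to right. For fixed $r\ge s_0$, the arc $[r,a_j]$ has Euclidean length at most $Cy(r)$ by Lemma \ref{lem:basic}. Hence $\gamma_j(a_j)\to(1,0)$, and likewise $\gamma_j(b_j)\to(-1,0)$. In particular $b_j-a_j\to\infty$, and by Step 1 there is no further loop.

After the catenary at $a_j$ the curve rises with $\sin\theta$ close to $1$. Let $u_j<b_j$ be the first point where $\sin\theta$ has dropped back to $\frac12$. The model at $u_j$ has $\sin\theta\ge\frac12$ on $(-\infty,0]$, with equality at $0$. So it is a cap, and hence a semicircle. Descending from it as in Step 2, we reach a catenary, which must be the one at $b_j$.

By Lemma \ref{lem:basic} again, in the rescaling at $u_j$ the points $\gamma_j(a_j)$ and $\gamma_j(b_j)$ converge to the two ends of this semicircle. Without rescaling they converge to $(1,0)$ and $(-1,0)$. So near $u_j$ the curves $\gamma_j$ converge to the unit semicircle, traversed from right to left.

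We have split a period into four intervals of bounded length, on which the curve is close to a semicircle or a catenary, and four intervals on which $|\sin\theta|\ge\frac12$. This proves (a)--(c).
\end{proof}

\subsection{Finiteness of the maximal time}
Let $\gamma$ be a maximal Willmore flow on $[0,T)$. We now define $\tau\in[0,\tau_*)$ by $\mathrm d\tau=\A^{-2}\mathrm dt$. By \eqref{eq:frenet}, \eqref{eq:evol} and \eqref{eq:flow},
\begin{equation}\label{eq:moments}
\partial_t\A=\frac14\int\frac{hG}{y},\qquad \partial_t\oint x^ky^2\dd x=-\frac12\int\frac{x^kG}{y}\quad(k=0,1).
\end{equation}
Since $\|yh\|_2^2=\E$ by \eqref{eq:id1}, we obtain
\begin{equation}\label{eq:tau}
\partial_\tau\E=-\tfrac14\D^2,\qquad |\partial_\tau\log\A|\le C\D .
\end{equation}

\begin{lemma}\label{lem:tau}
If $\tau_*=\infty$, then $\D\to0$ along a sequence $t_j\nearrow T$. If $\tau_*<\infty$, then $T<\infty$ and $\A$ stays between positive constants. In that case $L\to\infty$ and $\min y\to0$ along a sequence $t_j\nearrow T$.
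\end{lemma}
\begin{proof}
By \eqref{eq:tau}, $\D\in L^2(0,\tau_*)$, which gives the first claim. If $\tau_*<\infty$, then $\D\in L^1(0,\tau_*)$. So $\log\A$ is bounded and $T=\int\A^2\dd\tau<\infty$. By (F2), $L$ is unbounded, and $\min y^2\le\A/L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The turning number is preserved. By (F3), $\E$ is strictly decreasing, so we may assume $\E(\gamma_0)<24$.

(i) If $T=\infty$, then $\tau_*=\infty$ by Lemma \ref{lem:tau}. So Proposition \ref{prop:PS} applies to translated and rescaled curves $\gamma(t_j)$. Its part (b) gives the claim.

(ii) The symmetry is preserved by uniqueness. Suppose that $\tau_*=\infty$, and apply Proposition \ref{prop:PS} as in (i). The lines of symmetry converge to $\{x=0\}$. So for large $j$ the curve meets its line of symmetry exactly twice, with opposite signs of $x'$. These two points must be $u=0$ and $u=\pi$. By symmetry, the two halves of the curve between them contribute equally to $\int\theta'=0$. Hence $\theta$ has the same value at $u=0$ and $u=\pi$, a contradiction. So $\tau_*<\infty$, and Lemma \ref{lem:tau} applies.

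(iii) Let $\V=\A^{-3/2}\oint y^2\dd x$. By \eqref{eq:moments} and \eqref{eq:tau}, $|\partial_\tau\V|\le C\D$. In Proposition \ref{prop:PS} the two sheets have opposite orientations, so $\V\to0$ there. Hence for each $\eta>0$ there is $\delta_\eta>0$ such that $\D\ge\delta_\eta$ for all curves with turning number zero, $\E\le17$ and $|\V|\ge\eta$.

Suppose $|\V(\gamma_0)|>2\eta$ and $\E(\gamma_0)<17$. As long as $|\V|\ge\eta$, we have $|\partial_\tau\V|\le-C\delta_\eta^{-1}\partial_\tau\E$. By (F4), the bound $|\V|\ge\eta$ therefore persists if $\E(\gamma_0)-16<\eta\delta_\eta/C$. Then $\D\ge\delta_\eta$ throughout, so $\tau_*<\infty$. These conditions on $\gamma_0$ are $C^2$-open. By Lemma \ref{lem:data}(b), for small $\eta$ they hold for curves with $\E$ arbitrarily close to $16$.
\end{proof}

\section{Singularities of the Willmore flow: infinite time}\label{sec:infinite}

Let $\Sym$ be the class of closed curves with $\gamma(u+\pi)=\Rf\gamma(u)$. It is preserved by the flow. Write $\Lambda=L/2$. Under $s\mapsto s+\Lambda$, the functions $y$ and $\sin\theta$ are periodic, while $x$, $\cos\theta$, $\kappa$, $h$, $G$ and $F$ are antiperiodic. In particular the turning number is zero. Define
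\[
\X=\E-16\ge0,\qquad \M=\A^{-2}\oint xy^2\dd x .
\]
We only consider curves with $\X\le1$. Near a double sphere, $\M$ measures the displacement of the two sheets along the axis.

Every curve in $\Sym$ meets $\{x=0\}$, so $|x|\le C\sqrt\A$ by Lemma \ref{lem:basic}. Along the flow, \eqref{eq:moments} and \eqref{eq:tau} then give
\begin{equation}\label{eq:M}
|\partial_\tau\M|\le C\D .
\end{equation}
We will show that for small $\delta$ the condition $\X<\delta^2\M^2$ is preserved and prevents the necks from closing in finite time.

\subsection{Comparison with a semicircle}
Call $\gamma\in\Sym$ \emph{normalized} if $\max y=y(0)=1$ and $\theta(0)=0$, where $0$ is the origin of arc length. This can be arranged by a dilation and a choice of that origin. We write $c=x(0)$, and we let $(\bar x,\bar y)=(\tanh s,\sech s)$, with tangent angle $\bar\theta$.

\begin{lemma}\label{lem:sheet}
Let $\gamma\in\Sym$ be normalized and of class $C^{1,1}$. Let $I=[a,b]\ni0$ be an interval of length at most $L$ on which $\sgn(s)\sin\theta\le\frac12$. Put $K(s)=\big|\int_0^s|\kappa|\big|$. Then on $I$
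\begin{equation}\label{eq:sh1}
e^{-|s|}\le y\le Ce^{-|s|},\qquad |\theta-\bar\theta|+|x-c-\bar x|+\frac{|y-\bar y|}{y}\le CK .
\end{equation}
Moreover,
\begin{align}
x(a)+x(b)&=2c+\int_I\frac{\sgn(s)\,y\kappa}{1-\sgn(s)\sin\theta}+O\big(y(a)+y(b)\big),\label{eq:sh2}\\
\int_Ixy^2\dd x&=\tfrac43c+O\Big(\int_Iy^3|\kappa|+y(a)+y(b)\Big).\label{eq:sh3}
\end{align}
\end{lemma}
\begin{proof}
We consider $s\ge0$. For $s\le0$, use the curve $\Rf\gamma(-s)$. Since $0\le(\log y+s)'=1+\sin\theta\le2\cos^2\theta$, Lemma \ref{lem:basic} gives the bounds on $y$.

The bounded function $\phi=\cos\theta/(1-\sin\theta)=\tan(\frac\theta2+\frac\pi4)$ satisfies
\[
\phi'+\phi=\frac{\kappa}{1-\sin\theta},\qquad (x+y\phi)'=\frac{y\kappa}{1-\sin\theta},\qquad \phi(0)=1 .
\]
The second equation gives \eqref{eq:sh2}. The first gives $|\theta-\bar\theta|\le4\int_0^se^{r-s}|\kappa(r)|\dd r$. So both $|\theta-\bar\theta|$ and $\int_0^s|\theta-\bar\theta|$ are at most $4K$. Hence $|\log(y/\bar y)|\le4K$ and $|x'-\bar x'|\le CyK$, and \eqref{eq:sh1} follows.

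By \eqref{eq:sh1}, $|xy^2x'-(c+\bar x)\bar y^2\bar x'|\le Cy^3K$. By Fubini's theorem, $\int_Iy^3K\le C\int_Iy^3|\kappa|$. Since $\int_{-1}^1(c+\bar x)(1-\bar x^2)\dd\bar x=\frac43c$, we obtain \eqref{eq:sh3}.
\end{proof}

\begin{lemma}\label{lem:pinch}
There is a universal constant $C$ such that $|\M(\gamma_j)|\le C\sqrt{\X(\gamma_j)}+o(1)$ for every sequence $\gamma_j\in\Sym$ with $\X(\gamma_j)\le1$ and $L_j\to\infty$.
\end{lemma}
\begin{proof}
Normalize the curves. Then $\eps=\min y\to0$. Let $[-\ell_1,\ell_2]\ni0$ be a half period whose endpoints are global minima of $y$.

On the last interval of $[0,\ell_2]$ on which $y\le\sqrt\eps$, the function $\log y$ drops by $\frac12|\log\eps|$. Since $\int\cos^2\theta\le17$, this interval contains a point $b$ with $\sin\theta(b)\to-1$. By \eqref{eq:id1}, $\int_b^{\ell_2}\kappa^2\ge4-o(1)$. By Lemma \ref{lem:basic}, the arc $[b,\ell_2]$ has Euclidean length $o(1)$. Choose $a\in[-\ell_1,0]$ in the same way.

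On $I=[a,b]$ we then have $\int_I\kappa^2\le\frac12\X+o(1)$. Since $(\sin\theta)'\le\kappa^2/4$, Lemma \ref{lem:sheet} applies on $I$, and $\int_Iy|\kappa|\le C\sqrt\X+o(1)$. From $x(\ell_2)=-x(-\ell_1)$ we get $x(a)+x(b)=o(1)$. So \eqref{eq:sh2} gives $|c|\le C\sqrt\X+o(1)$, and \eqref{eq:sh3} gives the claim.
\end{proof}

\subsection{Gradient inequalities near the double sphere}
\begin{proposition}\label{prop:grad}
There are $C,\delta_1>0$ such that every $\gamma\in\Sym$ with $\X\le1$ and $\D\le\delta_1$ satisfies
\[
\X\le C\D^{3/2}\qquad\text{and}\qquad \X\le C\D^2+\frac{C\M^2}{|\log\D|}.
\]
\end{proposition}
\begin{proof}
By (F3), $\D>0$. It suffices to show that every normalized sequence with $D\to0$ has a subsequence along which both bounds hold with some constant $C$.

Apply Proposition \ref{prop:PS} to the curves translated by $-c$. By symmetry, $c\to0$. The minima adjacent to $0$ lie at points $-\ell_1<0<\ell_2$ with $\ell_1+\ell_2=\Lambda$, and they have the same height $\eps\to0$. Lemma \ref{lem:sheet} applies on $I=[-\ell_1,\ell_2]$, so $\Lambda=2|\log\eps|+O(1)$. Put
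\[
\varsigma=\cos\theta(\ell_2)=-\cos\theta(-\ell_1)\in\{\pm1\},\qquad \xi=x(\ell_2)=-x(-\ell_1)\to1 .
\]

\emph{Step 1: curvature.} We claim that
\begin{equation}\label{eq:K}
\big|y\kappa-2\sgn(s)\varsigma\eps\big|\le C\big(Dy^2+\eps y^{1/2}\big)\ \text{ on }I,\qquad |\kappa(0)|+|\kappa'(0)|\le C(D+\eps).
\end{equation}
By symmetry it suffices to consider $s\ge0$. Since $F$ is antiperiodic, it has a zero. So $|F|\le CD$ by \eqref{eq:id2} and \eqref{eq:small}. For a fixed $s_0$ we have $\sin\theta\le-\frac12$ on $J=[s_0,\ell_2-s_0]$. Equation \eqref{eq:first} gives $|h|+|h'|\le C(1+s)$ on $J$, and \eqref{eq:id2} extends this bound up to $\ell_2$.

Let $\psi=y\kappa=2y\cos\theta+y^2h$. Since $\psi'=y^2h'$, we get $\psi=2\varsigma\eps+O(\eps^{3/2})$ on $[\ell_2-s_0,\ell_2]$. On $J$, \eqref{eq:first} gives
\[
|\psi'|\le CDy^2+y|h|\,|\psi|\le CDy^2+Cy^{1/2}|\psi| .
\]
Gronwall's lemma, applied backward from $\ell_2-s_0$, gives $|\psi|\le C(\eps+Dy^2)$. Integrating the bound for $\psi'$ then proves the first part of \eqref{eq:K} on $J$. In particular $|\kappa|+|\kappa'|\le C(D+\eps)$ at $s_0$. The equation $2\kappa''=G+(2-\kappa^2)\kappa$ and \eqref{eq:small} extend this to $[0,s_0]$, which proves \eqref{eq:K}.

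\emph{Step 2: displacement.} On $I$ we have $(1-\sgn(s)\sin\theta)^{-1}=\frac12+O(\cos^2\theta)$. Inserting \eqref{eq:K} into \eqref{eq:sh2} and \eqref{eq:sh3} gives
\begin{equation}\label{eq:c}
2c=-\varsigma\eps\Lambda+O(D+\eps),\qquad \oint xy^2\dd x=-\tfrac43\varsigma\eps\Lambda+O(D+\eps).
\end{equation}
Since $\Lambda\to\infty$, it follows that
\begin{equation}\label{eq:epsM}
\eps\Lambda\le C(|\M|+D).
\end{equation}

\emph{Step 3: energy.} Let $q=c-1$ and $\tilde\gamma=-1/(\gamma-q)$. This is the image of $\gamma$ under an orientation preserving isometry, so $s$, $\kappa$ and $G$ are unchanged. On $[0,\ell_2]$, the height $\tilde y=y/|\gamma-q|^2$ is comparable to $y$. Moreover,
\[
\sin\tilde\theta=(\log\tilde y)'=\sin\theta-2\,\frac{(x-q)x'+yy'}{|\gamma-q|^2}.
\]
Thus $\sin\tilde\theta(0)=-1$ and $\sin\tilde\theta(\ell_2)=-2\varsigma\eps/(\xi+1-c)+O(\eps^3)$.

Let $Z=\frac12|\tilde h|+|\tilde h'|$. Since $\cos\tilde\theta(0)=0$, \eqref{eq:K} gives $Z(0)\le C(D+\eps)$. By \eqref{eq:id2}, $Z'\le(\frac12+\kappa^2)Z+|G|/\tilde y$. Hence $Z\le C(D+\eps)e^{s/2}$, and so $\int_0^{\ell_2}\tilde y^2\tilde h^2\le C(D+\eps)^2$. The first identity in \eqref{eq:id1}, applied to $\tilde\gamma$, now gives
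\[
\int_0^{\ell_2}\kappa^2=4-\frac{8\varsigma\eps}{\xi+1-c}+O\big((D+\eps)^2\big).
\]
The same argument for $\Rf\gamma(-s)$ replaces $(\varsigma,c)$ by $(-\varsigma,-c)$, and gives
\[
\int_{-\ell_1}^0\kappa^2=4+\frac{8\varsigma\eps}{\xi+1+c}+O\big((D+\eps)^2\big).
\]
Adding the two formulas and using \eqref{eq:c}, we find
\begin{equation}\label{eq:X}
\X\le C\eps|c|+C(D+\eps)^2\le C(\eps^2\Lambda+D^2).
\end{equation}

\emph{Step 4: the necks are controlled by the gradient.} We show that $\eps\le CD$. Put
\[
B=\kappa'\cos\theta+\tfrac12\kappa^2\sin\theta,\qquad Q=y^2F-2y\kappa .
\]
Using $yF=\kappa'\sin\theta-\frac12\kappa^2\cos\theta+\kappa$ and \eqref{eq:frenet}, one computes
\begin{gather*}
B'=x'F+\tfrac12G\cos\theta,\qquad Q'=-2x'B+\tfrac12Gy\sin\theta,\\
y^2\kappa^2=(y^2)'B-x'(y^2F+Q).
\end{gather*}
Integrating by parts over the closed curve, and using \eqref{eq:id2}, we obtain
\begin{align*}
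\int y^2\kappa^2&=\int(x^2-2y^2)x'F+\frac12\int G\big((x^2-y^2)\cos\theta+xy\sin\theta\big),\\
0=\int B'&=\frac12\int G\Big(\cos\theta-\frac{x\sin\theta}{y}\Big).
\end{align*}
The function $(x^2-2y^2)x'$ is antiperiodic, so it has an antiperiodic primitive $\Phi$. Add the two identities and integrate by parts once more. This gives
\begin{equation}\label{eq:virial}
2\int y^2\kappa^2=\int\frac{G\Psi}{y}\le D\|y\Psi\|_2,
\end{equation}
where $\Psi$ is the antiperiodic function
\[
\Psi=(x^2-y^2+1)\,y\cos\theta+(xy^2-x-\Phi)\sin\theta .
\]
On the unit semicircle, $\cos\bar\theta=\bar y$ and $\sin\bar\theta=-\bar x$, and the odd primitive is $\bar\Phi=\bar x^3-2\bar x$. With these values $\Psi$ vanishes identically. So by \eqref{eq:sh1},
\[
|\Psi|\le C\big(|c|+K+|\Phi-\bar\Phi|\big),\qquad |\Phi'-\bar\Phi'|\le Cy\,(|c|+K)\qquad\text{on }I .
\]
By \eqref{eq:K} and \eqref{eq:c}, $K\le C(\eps/y+D)$ and $|c|\le C(\eps\Lambda+D)$. The values of $\Phi$ at the two ends of $I$ sum to zero, and those of $\bar\Phi$ sum to $O(\eps^2)$. Hence $|\Phi-\bar\Phi|\le C(\eps\Lambda+D)$ on $I$, and $\|y\Psi\|_2\le C(\eps\Lambda+D)$.

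On the other hand, \eqref{eq:K} gives $\int y^2\kappa^2\ge\eps^2\Lambda-CD^2$. So \eqref{eq:virial} yields $\eps^2\Lambda\le CD\eps\Lambda+CD^2$, and therefore $\eps\le CD$.

\emph{Conclusion.} Step 4 gives $\eps^2\Lambda\le C\eps^{3/2}\le CD^{3/2}$, and $\Lambda\ge|\log D|$ for large $j$. By \eqref{eq:epsM}, $\eps^2\Lambda\le C(\M^2+D^2)/\Lambda$. Both claims now follow from \eqref{eq:X}.
\end{proof}

\subsection{Collapse to a doubly covered sphere}
\begin{proof}[Proof of Theorem \ref{thm:C}]
Fix a small $\delta>0$, depending only on the constants in \eqref{eq:M}, Lemma \ref{lem:pinch} and Proposition \ref{prop:grad}. By Lemma \ref{lem:data}(a), there are $\gamma_0\in\Sym$ with $\X<\delta^2\M^2$ and with $\X_0=\X(\gamma_0)$ arbitrarily small. Along the flow starting at $\gamma_0$ we have $0<\X\le\X_0$, by (F3) and (F4).

We first show that $\X<\delta^2\M^2$ persists. At a first time of equality, \eqref{eq:tau} and \eqref{eq:M} give
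\[
0\le\partial_\tau(\X-\delta^2\M^2)\le-\tfrac14\D^2+C\delta^2|\M|\D .
\]
So $\D\le C\delta^2|\M|=C\delta\sqrt\X\le C\delta\sqrt{\X_0}$. If $\X_0$ is small, Proposition \ref{prop:grad} yields
\[
\X\le\Big(C\delta^2+\frac{C}{\delta^2|\log\D|}\Big)\X .
\]
This is impossible if first $\delta$ and then $\X_0$ is chosen small enough. In particular, $\M$ never vanishes.

Suppose that $\tau_*<\infty$. By \eqref{eq:M} and \eqref{eq:tau}, $\M$ has a limit $\M_*$ at $\tau_*$, and
\[
|\M_*-\M(\tau)|\le C\sqrt{(\tau_*-\tau)\X(\tau)}\le C\delta\sqrt{\tau_*-\tau}\,|\M(\tau)| .
\]
Taking $\tau$ close to $\tau_*$ shows that $\M_*\neq0$. But Lemmas \ref{lem:tau} and \ref{lem:pinch} give $|\M_*|\le C\delta|\M_*|$, a contradiction for small $\delta$. Hence $\tau_*=\infty$.

Proposition \ref{prop:grad} gives $\X^{2/3}\le C\D$ when $\D\le\delta_1$, and this inequality is trivial otherwise. Thus $-\partial_\tau\X^{1/3}\ge\D/C$, and $\int_0^\infty\D\dd\tau<\infty$. By \eqref{eq:tau}, $\A$ has a positive limit. Therefore $T=\infty$, and
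\[
\int_0^\infty\|\partial_tf\|_{L^2(\mathrm d\mu)}\dd t=C\int_0^\infty\A\D\dd\tau<\infty .
\]
For $\varphi\in C^1_c(\R^3)$ we have $|\partial_t\int\varphi(f)\dd\mu|\le C_\varphi\|\partial_tf\|_{L^2(\mathrm d\mu)}$, because area and energy are bounded. So the area measures converge weakly as $t\to\infty$.

By Lemma \ref{lem:tau} and Proposition \ref{prop:PS}, the limit is twice the area measure of a round sphere, and $\min y\to0$ along a sequence of times. At a minimum of $y$, one principal curvature has modulus $1/y$. Hence the curvature is unbounded.
\end{proof}

\appendix
\section{Tori built from Delaunay surfaces}\label{app}

The following construction is an immersed variant of Scharrer's embedded Delaunay tori \cite{Scharrer}.

\begin{lemma}\label{lem:data}
\begin{enumerate}[(a)]
\item There are smooth curves in $\Sym$ along which $\X\to0$ and $\X/\M^2\to0$.
\item There are smooth closed curves with turning number zero along which $\E\to16$ and $|\V|$ is bounded away from zero.
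\end{enumerate}
\end{lemma}
\begin{proof}
(a) For small $\eps>0$, start at $(c,1)$ with $\theta=0$. Let $y$ decrease from $1$ to $\eps$ in both directions, subject to
\[
y\cos\theta=\frac{y^2\pm\eps}{1\pm\eps},
\]
with the upper sign for $s>0$. These arcs generate pieces of an unduloid and of a nodoid. At their ends $\cos\theta=\pm1$. Choose $c$ so that the two ends are exchanged by $\Rf$. Joining this arc to its image under $\Rf$ gives a normalized $C^{1,1}$ curve $\gamma_\eps\in\Sym$.

By \eqref{eq:frenet} and \eqref{eq:id1},
\[
h=-\frac{2}{1\pm\eps},\qquad y\kappa=\pm\frac{2\eps}{1\pm\eps},\qquad (y')^2=\frac{(1-y^2)(y^2-\eps^2)}{(1\pm\eps)^2}.
\]
Substituting $\eps/y=(\cos^2\alpha+\eps^2\sin^2\alpha)^{1/2}$, we get
\begin{align*}
\E(\gamma_\eps)&=\frac{16}{1-\eps^2}\int_\eps^1\frac{\eps^2\dd y}{y^2\sqrt{(1-y^2)(y^2-\eps^2)}}\\
&=\frac{16}{1-\eps^2}\int_0^{\pi/2}\sqrt{\cos^2\alpha+\eps^2\sin^2\alpha}\dd\alpha=16+O(\eps^2|\log\eps|).
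\end{align*}
The first bound in \eqref{eq:K} holds with $\varsigma=1$ and with $D$ replaced by $0$. So the derivation of \eqref{eq:c} gives $|\M(\gamma_\eps)|\ge\eps|\log\eps|/C$. Thus $\X/\M^2\to0$. Mollification in $u$ preserves $\Sym$ and converges in $W^{2,2}$, so it produces smooth curves with the same properties.

(b) Let $(\xi,\eps)$ be the right end of the arc above, and put $\zeta_\eps=(\gamma_\eps-\xi)/\eps$. Near that point, the explicit formulas show that $\zeta_\eps$ converges in $C^1_{\rm loc}$ to the catenary $s+i\cosh s$. At arc length distance at least $r$ from that point, $|\zeta_\eps|\ge\frac12\cosh r$ for small $\eps$.

The curves $-1/\zeta_\eps$ have the same energy and turning number as $\gamma_\eps$. They converge locally to the inverted catenary $-1/(s+i\cosh s)$. The remaining part lies within distance $2/\cosh r$ of the origin, so by Lemma \ref{lem:basic} its Euclidean length is at most $C/\cosh r$. Hence $\V$ converges to its value on the inverted catenary. This value is nonzero by Green's theorem, because the inverted catenary together with the origin is a Jordan curve. Mollifying completes the proof.
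\end{proof}

\end{document}
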